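\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem}{Problem}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\vol}{vol}
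\title[Amenability at infinity for complexes of groups]
{Amenability at infinity for complexes of groups of dimension at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let a countable group act on a piecewise Euclidean CAT(0) complex
that has dimension at most three and finitely many shapes.
We prove that the group is exact if its vertex stabilizers are.
The complex need not be locally finite.
It follows that all two-dimensional Artin groups are exact.
\end{abstract}
\maketitle

\section{Introduction}
A countable group is \emph{exact}, or \emph{amenable at infinity},
when it acts amenably on some compact space (see \cite{bo}).
Such a group embeds coarsely in a Hilbert space and hence
satisfies the Novikov conjecture (\cite{sty}).
A basic permanence theorem says that a group acting on a tree
with exact vertex stabilizers is exact (\cite{dykema,tu}).
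The tree may be locally infinite, so the theorem covers
all amalgams and HNN extensions.
We are concerned with its higher dimensional analogue.

\begin{problem}
Let $\Ga$ act by simplicial isometries on a piecewise Euclidean CAT(0)
complex with finitely many shapes.
Is $\Ga$ exact whenever the vertex stabilizers are?
\end{problem}

Guentner and Niblo (\cite{gn}) proved this for cube complexes,
where hyperplanes are available.
Horbez and Huang (\cite{hh}) proved the analogue for piecewise
hyperbolic CAT($-1$) complexes, where asymptotic rays approach each other.
For buildings, see \cite{lecureux}.
A general complex has none of these structures, and to our knowledge
the problem has been open already in dimension two.
We solve it in dimensions two and three.
We do not solve it in higher dimensions.

\begin{thmA}\label{thmA:rel}
Let $X$ be a piecewise Euclidean $\mathrm{CAT}(0)$ simplicial complex of
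dimension at most three with finitely many isometry types of simplices.
Let a countable group $\Ga$ act on $X$ by simplicial isometries.
Then for every finite $F\subset\Ga$ and $\ve>0$, there are a finite set $E$
of vertices and a map $\mu\colon\Ga\to\Prob E$ such that
\[
\sup_{g\in\Ga}\sum_{s\in F}\|\mu^{sg}-s\mu^g\|_1<\ve.
\]
\end{thmA}

\begin{thmA}\label{thmA:exact}
Let $\Ga$ and $X$ be as in Theorem~\ref{thmA:rel}.
If all vertex stabilizers are exact, then $\Ga$ is exact.
If all vertex stabilizers embed coarsely in a Hilbert space,
then so does $\Ga$.
\end{thmA}

The point is that no local finiteness is assumed.
Thus Theorem~\ref{thmA:exact} applies to nonpositively curved triangles
and tetrahedra of arbitrary countable exact groups.
It also applies to Artin groups, through their Deligne complexes.
The \emph{dimension} of an Artin group is the largest rank of a finite
standard parabolic subgroup of the associated Coxeter group.

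\begin{corA}\label{corA:artin}
Every two-dimensional Artin group is exact.
So is every three-dimensional Artin group whose Deligne complex is
$\mathrm{CAT}(0)$ for the Moussong metric.
All subgroups of these groups satisfy the Novikov conjecture.
\end{corA}

By \cite{cd,charney,gh}, the condition in dimension three holds
whenever there is no parabolic subgroup of type $H_3$.
Exactness was known for Artin groups of type FC (\cite{gn}) and
for two-dimensional ones of hyperbolic type (\cite{hh}).
Recently Blufstein, Chepoi, Gui, and Osajda (\cite{bcgo})
proved it for those of almost large type.
These results do not cover, for instance, the Artin group of a complete graph
on at least four vertices that has one triangle labeled $(2,3,6)$
and all other edges labeled $7$.

The difficulty is visible in $X=\IR\times T$, where $T$ is a tree.
Let $p$ be an infinitely distant point of the ultrapower of $X$
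whose direction is that of $\IR$.
Its Busemann function is constant on $\{0\}\times T$
and says nothing about the action on $T$.
The internal function $d(\,\cdot\,,p)$ is still strictly convex there,
but only at infinitesimal scales.
The idea of using the internal functions on an ultrapower, and of proving
amenability one scale after another, is taken from Ozawa's proof
that free groups are uniformly exact (\cite{ozawa}).
We also borrow two devices from his treatment of $\IR$-trees.
One is integration against a length measure.
The other is the use of a solvable group of Euclidean isometries
to absorb a continuous parameter.
Our induction is on the dimension of an invariant convex set,
as in the Adams--Ballmann theorem (\cite{ab,cl}).

The new issue is that infinitesimal information can be read off measurably
only at points that are known exactly.
We use the points with coordinates in a countable real closed field $K$.
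The convex sets that arise in the induction may contain no such point.
We show that in dimension at most three they can be replaced,
almost equivariantly, by sets that do, unless there is an invariant flat set.

\section{Main theorem for fields of ordered complexes}
Theorem~\ref{thmA:rel} will be deduced from the statement below.
Its terms are defined in the next two sections.

\begin{thm}\label{thm:main}
Let $\Ga$ be a countable group and let $X$ be an ordered field of complexes
of dimension at most three over a nonsingular $\Ga$-space.
If $X$ has an equivariant point at infinity, then $X$ is amenable.
\end{thm}

\section{Complexes and convex orders}
Fix a finite set $\cS$ of Euclidean simplices of dimension at most three.
By a \emph{complex} we mean a CAT(0) simplicial complex $X$
whose simplices are isometric to members of $\cS$.
The \emph{carrier} of a point is the simplex containing it in its interior.
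We use the following facts from Chapters I.7 and II.5 of \cite{bh}.
\begin{itemize}
\item
The space $X$ is complete, and its simplices are isometrically embedded.
\item
A small ball about $x$ lies in the union of the simplices containing $x$ and
is isometric to a ball in the tangent cone at $x$.
This cone is the product of the tangent space of the carrier
and the cone over its link.
\item
A geodesic of length at most $\ell$ is a concatenation of at most $N(\ell)$
segments, each lying in a simplex.
Here $N(\ell)$ depends only on $\ell$ and $\cS$ (I.7.28 in \cite{bh}).
\end{itemize}
Barycentric coordinates give a Lipschitz map $\beta\colon X\to\Prob V$,
where $V$ is the vertex set.
For a closed convex set $Y\subset X$, put
$\dim Y\coloneqq\max_\sigma\dim(Y\cap\sigma)$, where $\sigma$ runs over the simplices.
If $X$ is countable and $Y$ contains an isometric copy of a Euclidean $k$-ball,
then $\dim Y\geq k$ by the Baire category theorem.

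Fix a countable real closed field $K\subset\IR$ that contains
the edge lengths of $\cS$.
Each member of $\cS$ can be realized with vertices in $K^3$.
A \emph{$K$-point} of $X$ is a point whose barycentric coordinates are in $K$.
We write $Y(K)$ for the set of $K$-points of $Y\subset X$.
By the Tarski--Seidenberg principle (\cite{bcr}), a nonempty semialgebraic
set defined over $K$ has a point with coordinates in $K$.
If the set is finite, all of its points have coordinates in $K$.

\begin{lem}\label{lem:rational}
Let $x,y\in X(K)$.
Then $[x,y]$ is a concatenation of segments that lie in simplices and
have endpoints in $X(K)$.
In particular, $d(x,y)\in K$, and the point $(1-t)x+ty$ of $[x,y]$ is
a $K$-point for every $t\in K\cap[0,1]$.
\end{lem}
\begin{proof}
Take a chain of simplices $\tau_1,\ldots,\tau_n$ that carries $[x,y]$.
The length of a broken line from $x$ to $y$ through this chain is
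a function on $\prod_j(\tau_j\cap\tau_{j+1})$ that is semialgebraic over $K$.
Its minimum is $d(x,y)$, and it is attained at a tuple of $K$-points.
\end{proof}

\begin{defn}
A \emph{convex order} on $X$ is a total preorder $\le$ on $X(K)$ such that
$z<\max\{x,y\}$ whenever $x,y,z$ are distinct $K$-points with $z\in[x,y]$.
\end{defn}

For example, every $p\in X$ defines a convex order by
$x\le y\Leftrightarrow d(x,p)\le d(y,p)$,
because $d(\,\cdot\,,p)^2$ is strictly convex.

\section{Amenability of fields}
Let $\Ga$ be a countable group.
A \emph{nonsingular $\Ga$-space} $(\Om,m)$ is a probability space,
not necessarily standard, with a measurable action that preserves null sets.
Only the measure class will matter.
We discard invariant null sets freely.

A \emph{field of complexes} $X$ over $\Om$ consists of complexes $X_\om$
with vertex sets $V_\om\subset\IN$ and of simplicial isometries
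$s\colon X_\om\to X_{s\om}$ that form an action.
The simplices, the edge lengths, and the action are required
to depend measurably on $\om$.
The field is \emph{ordered} if it is given a measurable and equivariant
family of convex orders.
A \emph{section} is a map $\om\mapsto x(\om)\in X_\om$ whose
barycentric coordinates are measurable.
The group acts on sections by $(s\cdot x)(\om)\coloneqq sx(s^{-1}\om)$.

A \emph{convex subfield} $Y$ is an equivariant family of nonempty closed
convex sets $Y_\om\subset X_\om$ in which the values of countably many
sections are dense.
An \emph{equivariant point at infinity} of $Y$ is an equivariant family
$\xi_\om\in\partial Y_\om$ represented by a measurable family of rays.
We write $\dim Y\le k$ if $\dim Y_\om\le k$ for all $\om$.
The constructions below use only countable operations on sections and
nearest point projections, so they preserve measurability.
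A choice among countably many objects is always made by taking the first one.
We often omit $\om$ from the notation.

\begin{defn}
A sequence of measurable families $\om\mapsto\mu_n^\om$ of probability measures
is \emph{asymptotically equivariant} if
$\|\mu_n^{s\om}-s\mu_n^\om\|_1\to0$ in measure for every $s\in\Ga$.
The field $X$ is \emph{amenable} if there is such a sequence
with $\mu_n^\om\in\Prob V_\om$.
\end{defn}

It is enough to find such measures on $X_\om$,
since we can integrate $\beta$ against them.
Also, the pieces of a countable invariant partition of $\Om$
may be treated separately.

By a \emph{bundle} over $\Om$ we mean either $\Om\times\IR$ with Lebesgue measure
on the fibers, or a measurable subset of $\Om\times\IN$ with counting measure
on the fibers.
It comes with a measurable $\Ga$-action that covers the action on $\Om$
and preserves the fiber measures.
A bundle is again a nonsingular $\Ga$-space, and ordered fields pull back to it.
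The proof of the next lemma follows the one for the boundary of
an $\IR$-tree in \cite{ozawa}.

\begin{lem}\label{lem:bundle}
Let $\Om'$ be a bundle over $\Om$ whose fibers carry asymptotically equivariant
probability densities $\eta_n^\om$.
If the pull-back of $X$ to $\Om'$ is amenable, then so is $X$.
\end{lem}
\begin{proof}
Let $(\zeta_l)_l$ witness amenability of the pull-back, and put
$\mu^\om\coloneqq\int\eta_n^\om(z)\zeta_l^{(\om,z)}\,dz$. Then
\[
\|\mu^{s\om}-s\mu^\om\|_1\le\|\eta_n^{s\om}-s\eta_n^\om\|_1
+\int\eta_n^\om(z)\|\zeta_l^{s(\om,z)}-s\zeta_l^{(\om,z)}\|_1\,dz.
\]
Integrate over $\om$.
The first term is small for large $n$.
For fixed $n$, the second tends to $0$ as $l\to\infty$.
\end{proof}

\begin{lem}\label{lem:flat}
Let $D_\om$ be a measurable family of nonempty convex subsets of Euclidean
spaces on which $\Ga$ acts by isometries.
Then their relative interiors carry asymptotically equivariant
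probability measures.
In particular, $X$ is amenable if it has a convex subfield whose fibers are
isometric to convex subsets of Euclidean spaces.
\end{lem}
\begin{proof}
Let $k\coloneqq\dim D$, take a section $x$, and use the normalized
$k$-dimensional volume on the ball $B(x,n)$ of $D$.
If $d(x,x')=r<n$, then $B(x,n-r)\subset B(x',n)\subset B(x,n+r)$.
By convexity,
$\vol B(x,n+r)\le(\frac{n+r}{n-r})^k\vol B(x,n-r)$.
\end{proof}

Put $\La_k\coloneqq K^k\rtimes O(k,K)$.
For $k\le2$, this countable group is solvable.
A subset of $K^k$ is \emph{$K$-convex} if it is closed under
convex combinations with coefficients in $K$.

\begin{lem}\label{lem:round}
Let $k\le2$.
\begin{enumerate}
\item
There are Borel maps $r_n\colon\IR^k\to\Prob(K^k)$ such that $r_n(a)$ is
supported within distance $1/n$ of $a$ and
$\sup_a\|r_n(ga)-gr_n(a)\|_1\to0$ for every $g\in\La_k$.
\item
Let $\Ga$ act on $\Om\times K^k$ through a measurable cocycle into $\La_k$.
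Let $H_\om\subset K^k$ be a measurable equivariant family of $K$-convex sets
that affinely span $K^k$.
Then the sets $H_\om$ carry asymptotically equivariant probability measures.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Ad}(1).
Take a F{\o}lner sequence $\Phi_n\subset\La_k$.
For $g\in\Phi_n$, consider the uniform measure on those points of
$g(n^{-1}\IZ^k)$ that are nearest to $a$.
Let $r_n(a)$ be the average of these measures.
Then $\|r_n(ga)-gr_n(a)\|_1\le|g\Phi_n\triangle\Phi_n|/|\Phi_n|$
for every $g\in\La_k$.

\textbf{Ad}(2).
Let $D_\om$ be the interior of the real convex hull of $H_\om$.
One has $D_\om\cap K^k\subset H_\om$.
Take measures $\lambda_n^\om$ on $D_\om$ from Lemma~\ref{lem:flat} and put
$\nu_n^\om\coloneqq\int r_{l(n)}(a)\,d\lambda_n^\om(a)$.
If $l(n)\to\infty$ fast enough, then $(\nu_n)_n$ is asymptotically equivariant
and $\nu_n^\om(H_\om)\to1$ in measure.
Move the remaining mass to any point of $H_\om$.
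\end{proof}

\section{Limits of ordered fields}
A limit of strictly convex functions need not be strictly convex.
We now show that a limit of convex orders is a convex order.

Let $I$ be a measurable space with a $\Ga$-action and
a finitely additive probability measure $\bm$.
Let $\Om$ be the compact space of ultrafilters of measurable subsets of $I$,
with its Baire $\sigma$-algebra.
A bounded measurable function $f$ on $I$ gives a continuous function
$\om\mapsto\Lim_\om f$ on $\Om$.
There is a unique probability measure $m$ on $\Om$ with
$\int\Lim_\om f\,dm(\om)=\bm(f)$ for all such $f$.

\begin{lem}\label{lem:limit}
Let $X$ be an ordered field over $I$ and let $\cF$ be a nonempty countable
$\Ga$-invariant set of sections.
Assume that $m$ is quasi-invariant and that $\Lim_\om d(x,y)<\infty$
almost everywhere for all $x,y\in\cF$.
Then there is an ordered field $X'$ over $\Om$ with the following properties.
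\begin{enumerate}
\item
Every $x\in\cF$ defines a section $x(\om)$ of $X'$.
This assignment is equivariant, and $d(x(\om),y(\om))=\Lim_\om d(x,y)$.
\item
Suppose that the values at $\om$ of four members of $\cF$ are affinely
independent interior points of a $3$-simplex.
Then the same holds at some $i\in I$.
\item
If $X'$ is amenable, then for every finite $F\subset\Ga$ and $\ve>0$ there is
a measurable family $\mu^i\in\Prob V_i$ with
$\bm\bigl(i\mapsto\sum_{s\in F}\|\mu^{si}-s\mu^i\|_1\bigr)<\ve$.
\end{enumerate}
\end{lem}
\begin{proof}
We build a countable invariant set $\cV$ of vertex-valued sections.
For each $x\in\cF$, put into $\cV$ four sections that list the vertices
of the carrier of $x$, with repetitions if necessary.
Next, take two formal convex combinations of members of $\cV$
with constant coefficients in $K$.
Where both define points of $X_i$, choose a chain with the fewest simplices
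that carries the geodesic between them.
For every $j$, put into $\cV$ four sections that list the vertices of the
$j$-th simplex, defined arbitrarily where there is none.
Repeat this step countably many times, adding all translates each time.

Fix $o\in\cF$.
The vertices of $X'_\om$ are the germs at $\om$ of those $v\in\cV$ that
satisfy $\Lim_\om d(v,o)<\infty$.
We enumerate $\cV$ and label a germ by its first representative.
Germs span a simplex of a given shape if their representatives do so
on a set belonging to $\om$.
Every $K$-point $x$ of $X'_\om$ then lifts to $K$-points $x(i)\in X_i$
with the same coordinates, for $i$ in a set belonging to $\om$.
Declare $x\le y$ if $x(i)\le y(i)$ on such a set.
The action is induced by $v\mapsto s\cdot v$.

We claim that any two $K$-points $x,y$ of $X'_\om$ satisfy
\begin{equation}\label{eq:exact}
\{ i : d(x(i),y(i))=d(x,y)\}\in\om,
\end{equation}
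where $d(x,y)$ is measured in the path metric of $X'_\om$.
Indeed, $d(x(i),y(i))$ is bounded by some $\ell$ on a set in $\om$.
There the chosen chains have at most $N(\ell)$ simplices,
so they involve only finitely many members of $\cV$.
The coincidences, simplices, and edge lengths among these members and
those defining $x$ and $y$ can form only finitely many patterns.
One pattern therefore occurs on a set in $\om$.
On that set $d(x(i),y(i))$ equals a constant $c$, namely the least length
of a broken line through the chain.
The same chain exists in $X'_\om$, so $d(x,y)\le c$.
Conversely, a broken line in $X'_\om$ whose corners are $K$-points
lifts to broken lines of the same length, so $d(x,y)\geq c$.

By \eqref{eq:exact}, every finite set of $K$-points of $X'_\om$ is isometric
to its lift for all $i$ in a set belonging to $\om$.
Hence the complete geodesic space $X'_\om$ satisfies the four point
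condition and is CAT(0) (II.1.11 in \cite{bh}).
Betweenness is a metric relation, so the order is convex.
For $x\in\cF$, define $x(\om)$ by taking the limits of its
barycentric coordinates.
Then (1) follows from \eqref{eq:exact} by approximation,
and (2) follows from the definition.

For (3), take an almost equivariant family $\om\mapsto\Prob V'_\om$ and
view it as a measurable map $\Om\to\Prob\cV$.
It can be approximated in measure by a locally constant map $c$
whose values have finite support.
By quasi-invariance, the family of measures on germs given by $c$
is still almost equivariant.
The map $c$ comes from a measurable map on $I$ with finitely many values.
Put $\mu^i\coloneqq\sum_vc^i(v)\delta_{v(i)}$.
Then $\Lim_\om\|\mu^{si}-s\mu^i\|_1$ is the corresponding
quantity for the germs at $\om$, and (3) follows.
\end{proof}

\begin{defn}
A \emph{cylinder} is a convex subfield $P$ with isometric splittings
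$P_\om=\IR\times Z_\om$ such that the first coordinate $h_\om\colon P_\om\to\IR$
is measurable and $h_{s\om}\circ s-h_\om$ is constant on $P_\om$
for all $s$ and $\om$.
\end{defn}

\begin{prop}\label{prop:flow}
Let $X$ be an ordered field and let $Y$ be a convex subfield with
an equivariant point at infinity.
Then there is an ordered field $X'$, over another nonsingular $\Ga$-space,
such that $X'$ contains a cylinder $P$ and amenability of $X'$ implies that of $X$.
If $\dim Y\le2$, then $\dim P\le2$.
\end{prop}
\begin{proof}
Let $(\Om,m)$ be the base of $X$, and let $\cU$ be a free ultrafilter on $\IN$.
Pull $X$ back to $I\coloneqq\IN\times\Om$ and put
$\bm(A)\coloneqq\Lim_\cU m(\{\om:(n,\om)\in A\})$.
Let $(\Om',m')$ be the associated space of ultrafilters.
For each $s$ and $\ve>0$ there is $\delta>0$ such that
$\bm(A)<\delta$ implies $\bm(sA)\le\ve$, because $m$ has this property.
Hence $m'$ is quasi-invariant.

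Let $\rho_\om$ be rays in $Y_\om$ that represent the point at infinity.
For $q\in\IQ$, put $x_q(n,\om)\coloneqq\rho_\om(\max\{n+q,0\})$.
Let $\cF$ be the set of sections generated by the $x_q$ under
translations and midpoints.
The distance between asymptotic rays does not increase, so
\[
d\bigl(x_q(n,\om),(s\cdot x_q)(n,\om)\bigr)
\le d\bigl(\rho_\om(0),s\rho_{s^{-1}\om}(0)\bigr).
\]
The right side is independent of $n$ and $q$.
It therefore has a finite limit at almost every $\om'\in\Om'$.
Thus Lemma~\ref{lem:limit} applies and gives $X'$.
By (3) of that lemma, amenability of $X'$ implies that of $X$.

For almost every $\om'$ one has $\Lim_{\om'}n=\infty$.
The maps $q\mapsto(s\cdot x_q)(\om')$, $s\in\Ga$, then extend to
parallel geodesic lines with a common orientation.
The group permutes these parametrized lines.
Let $P_{\om'}$ be their closed convex hull,
which is the closure of $\{x(\om'):x\in\cF\}$.
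By the product decomposition theorem (II.2.14 in \cite{bh}), $P$ is a cylinder.
If $\dim P_{\om'}=3$, then $P_{\om'}$ contains an open subset of a $3$-simplex.
All members of $\cF$ take values in $Y$, so Lemma~\ref{lem:limit}(2)
gives $\dim Y_\om=3$ for some $\om$.
\end{proof}

\section{Amenability of convex trees}
A one-dimensional convex set may contain no $K$-point.
We will order its branch points by sliding them to nearby $K$-points.

Let $Y$ be a closed convex subset of a countable complex with $\dim Y\le1$.
Two geodesics of $Y$ that issue from a point either share an initial segment
or make the angle $\pi$, since otherwise they would span a flat sector in $Y$.
So $Y$ is an $\IR$-tree.
Let $B$ be its set of branch points, and let $\sigma_y$ be the carrier of $y\in B$.

Opposite unit vectors in the tangent cone at $y$ have opposite components
along $\sigma_y$.
Every direction of $Y$ at $y$ belongs to a triple of pairwise opposite
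directions, so its component along $\sigma_y$ vanishes.
Thus \emph{$Y$ is orthogonal to $\sigma_y$ at $y$}.
In particular, $\dim\sigma_y\le2$ and $Y\cap\sigma_y=\{y\}$.
It follows that $B$ is countable and meets every segment in a finite set.
Hence $B$, if nonempty, is the vertex set of a simplicial tree,
in which two points are adjacent when no branch point lies between them.

For $y\in B$, let $A_y$ be the smallest affine subspace of the span of $\sigma_y$
that contains $y$ and is defined over $K$.

\begin{lem}\label{lem:slide}
For $y,y'\in B$, there is a unique affine map $\iota\colon A_y\to A_{y'}$
defined over $K$ with $\iota(y)=y'$.
It is a surjective isometry, and $d(x,\iota(x))=d(y,y')$ for all $x\in A_y$
sufficiently close to $y$.
\end{lem}
\begin{proof}
Two such maps agree on a subspace that is defined over $K$ and contains $y$.
This proves uniqueness.

Suppose $\ell\coloneqq d(y,y')>0$.
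By orthogonality, the projection onto $[y,y']$ sends $\sigma_y$ to $y$
and $\sigma_{y'}$ to $y'$.
Hence $d(\sigma_y,\sigma_{y'})=\ell$.
Subdivide $[y,y']$ at distinct points $y=y_0,\ldots,y_n=y'$ so that
each piece lies in a simplex.
Let $\sigma_j$ be the carrier of $y_j$, and let $u_j$ be the unit vector in the
direction of $y_j-y_{j-1}$.
The function $L(x)\coloneqq\sum_j|x_j-x_{j-1}|$ on $\prod_j\sigma_j$ has
minimum $\ell$.
Let $\Pi$ be the set of its minimizers.

For $x\in\Pi$, evaluate $L$ at the average of $x$ and $(y_j)_j$.
The value is at least $\ell$, so every triangle inequality involved
is an equality. Therefore
\[
\Pi=\Bigl\{x\in\prod_j\sigma_j : x_j-x_{j-1}\in\IR_{\geq0}u_j
\mbox{ for all }j,\ \sum_j\ip{x_j-x_{j-1},u_j}=\ell\Bigr\}.
\]
So $\Pi$ is a polytope.
As the set of minimizers of $L$, it is also semialgebraic over $K$.
Its finitely many extreme points are thus tuples of $K$-points.

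Let $\Pi'$ be the image of $\Pi$ in $\sigma_y\times\sigma_{y'}$.
For $(x,x')\in\Pi'$, each of $x$ and $x'$ is the projection of the other
to the respective simplex.
Projections are $1$-Lipschitz, so the polytope $\Pi'$ is the graph of an isometry.
Take the face of $\Pi'$ that contains $(y,y')$ in its relative interior.
Its affine span is the graph of an affine isometry defined over $K$.
By minimality, this isometry restricts to a bijection $\iota\colon A_y\to A_{y'}$.
For $x$ close to $y$, one has $(x,\iota(x))\in\Pi'$.
\end{proof}

\begin{prop}\label{prop:tree}
An ordered field that has a convex subfield $Y$ with $\dim Y\le1$ is amenable.
\end{prop}
\begin{proof}
Where $Y_\om$ has no branch point, it is an interval and
Lemma~\ref{lem:flat} applies.
So assume $B_\om\neq\emptyset$.
By uniqueness, the maps of Lemma~\ref{lem:slide} are compatible with
composition and with the action.
They identify all the pairs $(A_y,y)$, $y\in B_\om$, with one pair $(A_\om,a_\om)$.
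We may assume that $k\coloneqq\dim A_\om\le2$ is constant.
Choose an orthonormal affine frame over $K$ to identify $A_\om$ with $\IR^k$.
Then $\Ga$ acts through a cocycle into $\La_k$, and $a_\om$ is equivariant.

For $x\in K^k$ and $y\in B$, let $x_y\in A_y$ be the corresponding point.
Define a relation $\le_x$ on $B$ by
\[
y\le_xy'\iff x_y\in\sigma_y,\ x_{y'}\in\sigma_{y'},\mbox{ and }x_y\le x_{y'}.
\]
Let $B_0\subset B$ be finite.
By Lemma~\ref{lem:slide}, the map $y\mapsto x_y$ embeds $B_0$ isometrically
in $X(K)$ once $x$ is close enough to $a$.
Then $\le_x$ is a total preorder on $B_0$ that satisfies
\begin{equation}\label{eq:tree}
y<\max\{y',y''\}\quad\mbox{for distinct neighbors $y',y''$ of $y$.}
\end{equation}

Let $\pi_n^\om$ be the law of $\le_x$ when $x$ has the law $r_n(a_\om)$
of Lemma~\ref{lem:round}.
It is a probability measure on the compact space $2^{B_\om\times B_\om}$,
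and $\|\pi_n^{s\om}-s\pi_n^\om\|_1\to0$ for all $s$ and $\om$.
Apply Mazur's lemma to the countably many functions of $\om$ that give
the measures of basic clopen sets.
We obtain convex combinations of tails of $(\pi_n)_n$ that
converge weak$^*$ almost everywhere.
The limit $\pi^\om$ is equivariant.
It is concentrated on the total preorders of $B_\om$ that satisfy \eqref{eq:tree}.

Fix such a preorder.
By \eqref{eq:tree}, each $y$ has at most one neighbor $y'\le y$.
Put $S(y)\coloneqq y'$ if there is one, and $S(y)\coloneqq y$ otherwise.
For adjacent $y$ and $y'$, totality gives $S(y)=y'$ or $S(y')=y$.
So the measures $\theta_n(y)\coloneqq n^{-1}\sum_{j<n}\delta_{S^j(y)}$ satisfy
$\|\theta_n(y)-\theta_n(y')\|_1\le2/n$.
Take a section $y(\om)\in B_\om$ and put
$\mu_n^\om\coloneqq\int\theta_n(y(\om))\,d\pi^\om$.
Then $\|\mu_n^{s\om}-s\mu_n^\om\|_1$ is at most $2/n$ times the number
of edges between $y(s\om)$ and $sy(\om)$.
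\end{proof}

\begin{cor}\label{cor:cylinder}
An ordered field that contains a cylinder $P$ with $\dim P\le2$ is amenable.
\end{cor}
\begin{proof}
The group acts on the bundle $\Om\times\IR$ of heights by translations in the fibers.
The uniform densities on $[-n,n]$ are asymptotically equivariant.
The slices $h_\om^{-1}(z)$ form a convex subfield over $\Om\times\IR$.
A flat disc in a slice would give a flat $3$-ball in $P$,
so the slices have dimension at most one.
Apply Proposition~\ref{prop:tree} and Lemma~\ref{lem:bundle}.
\end{proof}

\section{Convex sets with dense $K$-points}
The following lemma is a variant of Theorem~1.1 in \cite{cl}.
We give an explicit construction, in the manner of \cite{km},
so that measurability and equivariance are evident.
We use Jung's inequality (Theorem~1.3 in \cite{cl}):
in a CAT(0) space of geometric dimension at most $k$, a set of diameter $\delta$
has circumradius at most $\delta\sqrt{k/(2k+2)}$.

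\begin{lem}\label{lem:infinity}
Let $Y$ be a closed convex subset of a complex.
A countable chain $\mathcal{C}$ of nonempty closed convex subsets of $Y$
with empty intersection determines a canonical point of $\partial Y$.
\end{lem}
\begin{proof}
Direct $\mathcal{C}$ by reverse inclusion.
Fix $o\in Y$ and let $p_C$ be its projection to $C$.
For $C'\subset C$, one has
\[
d(p_C,p_{C'})^2\le d(o,p_{C'})^2-d(o,p_C)^2.
\]
Hence $d(o,C)\to\infty$, since otherwise $p_C$ would converge to
a point of the intersection.
Consider the convex $1$-Lipschitz function
\[
b(y)\coloneqq\limsup_C\bigl(d(y,C)-d(o,C)\bigr)
\]
on $Y$. Let $f(r)$ be its infimum on the closed ball $B(o,r)$.

The inequality above also shows that the comparison angle at $o$ between
$p_C$ and $p_{C'}$ is at most $\pi/2$.
So the points at distance $r$ from $o$ on the segments $[o,p_C]$
form a set of diameter at most $\sqrt2r$.
Its circumcenter $c\in B(o,r)$ is within $\sqrt3r/2$ of all of them.
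Hence $f(r)\le b(c)\le-(1-\sqrt3/2)r$.
Since $f$ is convex and $f(0)=0$, the ratio $f(r)/r$ increases to a limit $-\alpha<0$.

Call a sequence $(y_n)_n$ in $Y$ \emph{steep} if
$d(o,y_n)\to\infty$ and $b(y_n)/d(o,y_n)\to-\alpha$.
For instance, any $y_n\in B(o,n)$ with $b(y_n)\le f(n)+1$ form a steep sequence.
Given a steep sequence, let $y_n(r)$ be the point of $[o,y_n]$ at distance $r$ from $o$.
By convexity, the midpoint $w$ of $y_n(r)$ and $y_l(r)$ satisfies
$\limsup_{n,l}b(w)\le-\alpha r$.
For each $\delta>0$ there is $M$ such that $f(t)\geq-(\alpha+\delta)t-M$ for all $t$.
It follows that $\liminf_{n,l}d(o,w)\geq(\alpha r-M)/(\alpha+\delta)$.
On the other hand,
\[
d(y_n(r),y_l(r))^2\le4\bigl(r^2-d(o,w)^2\bigr).
\]
Thus $\limsup_{n,l}d(y_n(r),y_l(r))/r$ tends to $0$ as $r\to\infty$.
This quantity is nondecreasing in $r$, so it vanishes identically.
Hence the segments $[o,y_n]$ converge to a ray.

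Interlacing shows that all steep sequences give the same ray.
A change of $o$ changes $b$ by a bounded function.
It therefore changes neither $\alpha$, nor the steep sequences,
nor their limit in $\partial Y$.
\end{proof}

\begin{prop}\label{prop:surface}
Let $X$ be an ordered field with a convex subfield $Y$ such that
$\dim Y\le2$ and $Y_\om(K)$ is dense in $Y_\om$ for all $\om$.
Then $X$ is amenable.
\end{prop}
\begin{proof}
For $x\in Y(K)$, let $C_x$ be the closure of $\{y\in Y(K):y\le x\}$.
By Lemma~\ref{lem:rational}, these sets form a chain of closed convex sets.
Put $C\coloneqq\bigcap_xC_x$.
Where $C$ is empty, Lemma~\ref{lem:infinity} gives an equivariant point
at infinity of $Y$.
There we conclude by Proposition~\ref{prop:flow} and Corollary~\ref{cor:cylinder}.

Elsewhere $C$ is a convex subfield, since the projections to $C_x$
converge to the projection to $C$.
By Proposition~\ref{prop:tree}, it suffices to show $\dim C\le1$.
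Suppose that $C$ contains an open flat disc $D$ in the interior of a simplex $\sigma$.
For every simplex $\tau\supset\sigma$, the convex set $Y\cap\tau$ has dimension two,
so it lies in the plane of $D$.
Hence $D$ is open in $Y$.

For each $x\in Y(K)$, the $K$-points $y\in D$ with $y\le x$ are therefore dense in $D$.
Every $K$-point $u\in D$ lies in a triangle spanned by three of them,
and its coordinates in that triangle belong to $K$.
So $u\le x$.
Thus all $K$-points of $D$ are minimal in $Y(K)$.
But the midpoint of two of them is strictly smaller, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:flow}, we may assume that $X$ contains a cylinder $P$,
with height $h$.
By Corollary~\ref{cor:cylinder}, we may assume that $\dim P_\om=3$ for all $\om$.
Let $U$ be the set of $K$-points that lie in the interior of $P\cap\sigma$
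for some $3$-simplex $\sigma$.
It is nonempty.
Let $G\subset\IR$ be the $K$-linear span of
$\{h(y)-h(y'):y,y'\in P(K)\}$.
One has $G_{s\om}=G_\om$.
We first show that $G$ carries a canonical Euclidean norm.

Let $x\in U$, and realize its carrier in $\IR^3$ with vertices in $K^3$.
For $y\in X$, let $\log_xy\in\IR^3$ be the initial velocity of the geodesic
$[0,1]\to X$ from $x$ to $y$.
Then $|\log_xy|=d(x,y)$, and $\log_x$ is $1$-Lipschitz by angle comparison.
By Lemma~\ref{lem:rational}, it maps $X(K)$ into $K^3$.
Let $v_x\neq0$ be the gradient of $h$ at $x$.
Since $h$ is affine along the geodesics of $P$,
\begin{equation}\label{eq:height}
h(y)-h(x)=\ip{v_x,\log_xy}\quad\mbox{for }y\in P.
\end{equation}
As $P$ contains a neighborhood of $x$, this gives $G=\ip{v_x,K^3}$.
Thus $k\coloneqq\dim_KG$ is $1$, $2$, or $3$.
The quotient norm
\[
|g|_x\coloneqq\min\{|w|:w\in K^3,\ \ip{v_x,w}=g\}
\]
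makes $G$ linearly isometric to $K^k$.
By \eqref{eq:height}, all $y,y'\in P(K)$ satisfy
\[
|h(y)-h(y')|_x\le|\log_xy-\log_xy'|\le d(y,y').
\]
Let $x'\in U$, and apply this to $y=x'+w$ and $y'=x'$ with $w\in K^3$ small.
We get $|\ip{v_{x'},w}|_x\le|w|$, and by homogeneity this holds for all $w\in K^3$.
Hence $|\cdot|_x\le|\cdot|_{x'}$.
By symmetry, the norm does not depend on $x$, and so it is $\Ga$-invariant.
We may assume that $k$ is constant.

\textbf{Case $k=3$.}
The map $w\mapsto\ip{v_x,w}$ is injective on $K^3$.
Let $z$ be the midpoint of $y,y'\in P(K)$.
Since $2h(z)=h(y)+h(y')$, equation \eqref{eq:height} gives
$2\log_xz=\log_xy+\log_xy'$.
By the parallelogram law and the CAT(0) inequality,
\[
|\log_xy-\log_xy'|^2=2d(x,y)^2+2d(x,y')^2-4d(x,z)^2\geq d(y,y')^2.
\]
So $\log_x$ is isometric on $P(K)$.
The closure of $P(K)$ is thus a convex subfield whose fibers are isometric to
convex subsets of $\IR^3$.
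Lemma~\ref{lem:flat} applies.

\textbf{Case $k\le2$.}
The set $H\coloneqq h(P(K))$ is $K$-convex by Lemma~\ref{lem:rational},
and it affinely spans a coset of $G$.
Identify this coset with $K^k$ by choosing an origin and an orthonormal basis.
Since the norm is invariant, $\Ga$ acts through a cocycle into $\La_k$.
By Lemma~\ref{lem:round}, the fibers of the bundle
$\Om'\coloneqq\{(\om,z):z\in H_\om\}$ carry asymptotically equivariant
probability measures.

Let $Y_{(\om,z)}$ be the closure of $\{y\in P_\om(K):h_\om(y)=z\}$.
This is a convex subfield over $\Om'$, and its $K$-points are dense.
It has dimension at most two, because $h$ is not constant on any
nonempty open subset of $P$.
By Proposition~\ref{prop:surface}, the pull-back of $X$ to $\Om'$ is amenable.
Lemma~\ref{lem:bundle} finishes the proof.
\end{proof}

\section{Exactness of groups}
\begin{proof}[Proof of Theorem~\ref{thmA:rel}]
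Fix a vertex $o$.
Start with $\Ga o$ and repeatedly add the carriers of the points on
geodesics between $K$-points.
This produces a countable invariant convex subcomplex.
So we may assume that $X$ is countable.

Consider the convex set of maps $\mu\colon\Ga\to\Prob V$ whose values
are supported in a common finite set.
Put $\Delta_\mu(g)\coloneqq\sum_{s\in F}\|\mu^{sg}-s\mu^g\|_1$,
which is convex in $\mu$.
Suppose that $\sup\Delta_\mu\geq\ve$ for every $\mu$.
In the real space $\ell_\infty\Ga$, separate the open convex set $\{f:\sup f<\ve\}$
from the convex set of functions that dominate some $\Delta_\mu$.
This gives a finitely additive probability measure $\bm$ on $\Ga$ with
$\bm(\Delta_\mu)\geq\ve$ for every $\mu$.
Average $\bm$ with a strictly positive convex combination of all its translates.
The associated measure $m$ on the Stone--\v{C}ech compactification $\Om$ of $\Ga$
is then quasi-invariant, and $\bm(\Delta_\mu)\geq\ve/2$ for every $\mu$.

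Take the constant field $X$ over $I\coloneqq\Ga$.
Order the fiber at $g$ by the distance to $go$.
For $q\in\IQ_{\geq0}$, let $\rho_q(g)$ be the point of $[o,go]$ at distance
$\min\{q,d(o,go)\}$ from $o$.
Then $(s\cdot\rho_q)(g)$ is the analogous point of $[so,go]$,
and it is within $2d(o,so)$ of $\rho_q(g)$.
Let $\cF$ consist of the sections $s\cdot\rho_q$ and the constant sections
at all $K$-points.
Lemma~\ref{lem:limit} gives an ordered field $X'$ over $\Om$.
The constant sections embed $X$ isometrically and equivariantly in every $X'_\om$.

Where $\Lim_\om d(o,go)<\infty$, the point $\rho_q(\om)$ is independent of
$q$ for large $q$ and is equivariant.
Elsewhere $q\mapsto\rho_q(\om)$ extends to a ray that represents
an equivariant point at infinity.
By Theorem~\ref{thm:main}, $X'$ is amenable.

Push the measures forward by the projections $X'_\om\to X$.
This shows that the constant field $X$ over $(\Om,m)$ is amenable.
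Approximate an almost equivariant map $\Om\to\Prob V$ in measure by
a locally constant one whose values have finite support.
Its restriction $\mu$ to $\Ga$ satisfies $\bm(\Delta_\mu)<\ve/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA:exact}]
We use the gluing theorems of Dadarlat and Guentner (Section~3 in \cite{dg}).
They say that a metric space is exact if, for all $R$ and $\ve$, it has a partition
of unity that has $\ell_1$-variation at most $\ve$ on pairs at distance at most $R$
and is subordinate to an equi-exact cover.
The same holds for coarse embeddability.

Give $\Ga$ a proper left invariant metric, and take $E$ and $\mu$ from
Theorem~\ref{thmA:rel}.
The functions $\varphi_v(g)\coloneqq\mu^{g^{-1}}(g^{-1}v)$, $v\in V$,
form a partition of unity on $\Ga$. For $s\in F$,
\[
\sum_v|\varphi_v(gs^{-1})-\varphi_v(g)|=\|\mu^{sg^{-1}}-s\mu^{g^{-1}}\|_1<\ve.
\]
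Each $\varphi_v$ is supported in a left translate of one of the finitely many sets
$\{g:g^{-1}e\in E\}$, $e\in E$.
Such a set is a finite union of right cosets of the stabilizer $\Ga^e$,
so it is coarsely equivalent to $\Ga^e$.
The gluing theorems therefore apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA:artin}]
An Artin group of dimension $k$ acts cocompactly on its modified Deligne complex,
which is a simplicial complex of dimension $k$ (\cite{cd}).
The Moussong metric on it is invariant and piecewise Euclidean.
For $k\le2$, this metric is CAT(0) by Section~4.4 in \cite{cd}.
The vertex stabilizers are Artin groups of spherical type.
These are linear (\cite{cw,digne}) and hence exact (\cite{ghw}).
Theorem~\ref{thmA:exact} gives exactness.
Exactness passes to subgroups and implies the Novikov conjecture.
\end{proof}

\end{document}
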